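\documentclass[10pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\h}{\mathrm{H}}
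\newcommand{\an}{\mathrm{an}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}

\title{Gerbes without twisted vector bundles\\ on smooth proper rigid spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Grothendieck asked whether every torsion class in $\h^2(X,\Gm)$ comes from an Azumaya algebra. In this paper we show that the answer is negative for smooth proper rigid analytic spaces, over every complete extension of $\Q_p$ and for every prime $p$. The examples are six-dimensional quotients of a period domain for the group $G_2$. Over $\mathbb{C}_p$ their Brauer group is finite, while their cohomological Brauer group contains $\Q/\Z$. The main step is an algebraization theorem, which recovers a vector bundle on the period domain from its restrictions to projective surfaces. It identifies the Brauer group of the quotient with the group of multipliers of finite-dimensional projective representations of a lattice, and that group is controlled by the congruence subgroup property.
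\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The subject of this article is the relation between two ways of describing a Brauer class. One is an Azumaya algebra over a space $X$; up to Morita equivalence, these form the Brauer group $\Br(X)$. The other is a $\Gm$-gerbe of finite order; these form the cohomological Brauer group $\Br'(X)$, the torsion subgroup of $\h^2_{\text{\'et}}(X,\Gm)$. For quasi-compact $X$ there is an inclusion
\begin{equation}\label{eq:brauermap}
\Br(X)\subseteq \Br'(X),
\end{equation}
and a gerbe lies in the smaller group if and only if it carries a twisted vector bundle of finite, positive rank. Grothendieck asked whether \eqref{eq:brauermap} is an equality \cite{Gro}.

The question makes sense in many geometries. For finite CW complexes, equality is a theorem of Serre, see \cite{Gro}. For schemes with an ample line bundle it is a theorem of Gabber \cite{Gab,dJ}. There is a non-separated scheme for which it fails \cite{EHKV}; we refer to \cite{GHM} for a recent account of the algebraic case. In complex-analytic geometry, equality holds for tori \cite{EN} and for K3 surfaces \cite{HS}. Schr\"oer proved it for Hopf manifolds and for compact surfaces with $b_1\neq 1$, using a criterion that involves the goodness of the fundamental group in the sense of Serre \cite{Sch}.

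We are concerned with rigid analytic spaces over $p$-adic fields. Here, Gabber's theorem carries over to projective spaces by GAGA, and an affinoid version can be found in \cite[Sec.~2.3.3]{Bar}. A proper rigid space, however, need not have an ample line bundle, and to our knowledge the question has remained open for such spaces. Our main result answers it.

\begin{maintheorem}\label{th:A}
For every prime $p$ there is a smooth, proper, geometrically connected rigid analytic space $X$ over $\Q_p$, of dimension six, with the following properties.
\begin{enumerate}[(a)]
\item There is a class $\alpha\in\Br'(X)$ of order two such that $\alpha_K\notin\Br(X_K)$ for every complete extension $K$ of $\Q_p$.
\item If $K$ is moreover algebraically closed, then $\Br(X_K)$ is finite, and $\Br'(X_K)$ contains a subgroup isomorphic to $(\Q/\Z)^b$. Here $b\geq 1$, and $X$ can be chosen with $b$ arbitrarily large.
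\end{enumerate}
\end{maintheorem}

Products with projective spaces give examples in all higher dimensions. The class $\alpha$ also stays outside of the Brauer group on every modification and every finite cover of $X$, see Corollary~\ref{co:covers}.

The space $X$ is a quotient $\Gamma\backslash\Omega$. Here, $\Omega$ is an open subset of the flag variety of the split group $G$ of type $G_2$, defined by a stability condition, and $\Gamma\subseteq G(\Q_p)$ is a torsion-free cocompact lattice. Such quotients were introduced by van der Put and Voskuil \cite{vdPV}, and $\Omega$ is a period domain in the sense of \cite{DOR}. For comparison, the analogous quotients of Drinfeld's half-space are projective \cite{Mus}, so that Gabber's theorem applies to them. The relevant difference is that Drinfeld's space is the complement of a family of hypersurfaces, whereas $\Omega$ is the complement of a family of subvarieties of codimension three.

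Every class $c\in\h^2(\Gamma,K^\times)$ defines a gerbe class $\alpha_c$ on $X_K$. We denote by $R(\Gamma,K)\subseteq \h^2(\Gamma,K^\times)$ the subgroup of multipliers of non-zero, finite-dimensional projective representations of $\Gamma$ over $K$. Such a representation gives a twisted vector bundle for $\alpha_c$. We prove that no further Brauer classes arise from other twisted sheaves.

\begin{maintheorem}\label{th:B}
Let $\Gamma\subseteq G(\Q_p)$ be a torsion-free cocompact lattice, let $X=\Gamma\backslash\Omega$, and let $K$ be a complete extension of $\Q_p$.
\begin{enumerate}[(a)]
\item For $c\in\h^2(\Gamma,K^\times)$ the following are equivalent: \textup{(i)} $\alpha_c\in\Br(X_K)$; \textup{(ii)} there is a $c$-twisted coherent sheaf of positive rank; \textup{(iii)} $c\in R(\Gamma,K)$.
\item If $K$ is algebraically closed, then the map $c\mapsto\alpha_c$ is injective, and restricts to an isomorphism $R(\Gamma,K)\cong\Br(X_K)$.
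\end{enumerate}
\end{maintheorem}

In order to deduce Theorem~\ref{th:A}, we choose for $\Gamma$ a group of automorphisms of the Cayley octonions. Its second Betti number is large because $G$ has rank two, and $R(\Gamma,K)$ is finite because $\Gamma$ has the congruence subgroup property. This mechanism is known in group theory: Deligne used the congruence subgroup property to find central extensions that are not residually finite \cite{Del}, and Hill obtained many more by comparing the cohomology of an arithmetic group with that of its profinite completion \cite{Hil}. Thus, $\Gamma$ violates the goodness hypothesis in Schr\"oer's criterion, and Theorem~\ref{th:B} turns this into an obstruction.

Theorem~\ref{th:B} rests on the following result, which involves no group. Let $Y$ be a smooth projective variety of dimension $n\geq 3$. We call a closed subset $F$ of the Berkovich space $Y^\an$ \emph{small} if each of its points lies in a closed analytic subspace, of dimension at most $n-3$, of some open subset of $Y^\an$.

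\begin{maintheorem}\label{th:C}
Let $K$ be an algebraically closed, complete extension of $\Q_p$, let $Y$ be a smooth connected projective variety over $K$ of dimension $n\geq 3$, and let $U\subseteq Y^\an$ be an open subset with small complement. Then, restriction to $U$ is an equivalence of categories
\[
\left\{\begin{array}{c}\text{reflexive coherent sheaves on $Y$}\\ \text{that are locally free over $U$}\end{array}\right\}
\;\cong\;
\left\{\begin{array}{c}\text{analytic vector}\\ \text{bundles over $U$}\end{array}\right\}.
\]
\end{maintheorem}

For extension theorems of Hartogs type in rigid geometry, across analytic subsets or balls, we refer to \cite{Lut}. Our proof of Theorem~\ref{th:C} is global. We restrict a vector bundle to all projective surfaces in $U$ and algebraize it along each of them with Grothendieck's Lefschetz theorem \cite{SGA2,Har}. Since these surfaces form a directed set, the results fit together without monodromy. Convergence is then proved by moving curves in a family, an idea that was used in complex geometry by Hirschowitz \cite{Hir}.

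The article has the following structure. In Section~\ref{sec:domain} we construct the spaces $\Omega$ and $X$ and describe the gerbes $\alpha_c$. In Section~\ref{sec:restriction} we study the restriction of vector bundles to projective subvarieties, and in Section~\ref{sec:algebraization} we prove Theorem~\ref{th:C}. Section~\ref{sec:comparison} contains the proofs of Theorems~\ref{th:B} and~\ref{th:A}. The required group cohomology is computed in Appendix~\ref{sec:lattices}, which is followed by a table of notation.

\section{Period domains and gerbes}\label{sec:domain}

We work with Berkovich spaces \cite{Ber90,Ber93}. All of them are good and strictly analytic, and we use the same symbols for the associated rigid spaces, which have the same coherent sheaves \cite[Sec.~1.6]{Ber93}. The completed residue field of a point $x$ is denoted by $\HH(x)$. Brauer groups are formed on the \'etale site of the rigid space \cite{dJvdP}.

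The results of Sections~\ref{sec:omega} and~\ref{sec:quotient} are instances of the construction of van der Put and Voskuil \cite{vdPV}; see also \cite{Shr} for a general cocompactness theorem. We include direct proofs in the case we need.

\subsection{The period domain}\label{sec:omega}

Let $G$ be the Chevalley group of type $G_2$, with split maximal torus $T$ and Borel subgroup $B\supseteq T$. The flag variety $Y:=G/B$ over $\Q_p$ has dimension six. We fix a regular dominant weight $\lambda$, and let $V$ be the irreducible representation over $\Q_p$ with highest weight $\lambda$. Then $Y$ is embedded in the space $\PP(V)$ of lines as the orbit of the highest weight line, and the line bundle $\OO(1)$ is $G$-equivariant.

Let $y$ be a point of $Y$ with values in some field, represented by a vector $\tilde y$ with weight components $\tilde y_\chi$. For $\nu\in X_*(T)\otimes\R$ we put
\[
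\wt(y):=\{\chi \mid \tilde y_\chi\neq 0\}
\quad\text{and}\quad
m(y,\nu):=\min_{\chi\in\wt(y)}\langle\chi,\nu\rangle .
\]

\begin{lemma}\label{lem:unstable}
There is a Zariski closed subset $Z\subseteq Y$ of dimension three with the following properties.
\begin{enumerate}[(a)]
\item If $y\in Z$, then $m(y,\nu)>0$ for some $\nu\in X_*(T)$.
\item If $y\notin Z$, then $m(y,\nu)<0$ for all non-zero $\nu\in X_*(T)\otimes\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $y$ lies in the Bruhat cell $BwB/B$, then $w\lambda\in\wt(y)$, and every other element of $\wt(y)$ is obtained from $w\lambda$ by adding positive roots. Hence, $m(y,\nu)=\langle w\lambda,\nu\rangle$ for dominant $\nu$. Translating by the normalizer of $T$, we see that $m(y,-)$ is given on each closed Weyl chamber by the pairing with a Weyl conjugate of $\lambda$. Since $\lambda$ is regular, $m(y,\nu)\neq 0$ for every coroot $\nu$.

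The set $Z_\nu:=\{y\mid m(y,\nu)>0\}$ is a linear section of $Y$. Let $Z$ be the union of the $Z_\nu$ over the twelve coroots $\nu$. Then (a) is clear. In type $G_2$ the boundary rays of the chambers are precisely the rays spanned by the coroots; this gives (b).

It remains to compute $\dim Z_\nu$, and we may assume that the coroot $\nu$ is dominant. Then $Z_\nu$ is the union of the cells with $\langle w\lambda,\nu\rangle>0$. The half-plane $\langle-,\nu\rangle>0$ consists of six chambers, and the dominant chamber is one of the two in the middle. The corresponding elements $w$ have lengths $2,1,0,1,2,3$. Thus, $\dim Z_\nu=3$.
\end{proof}

\begin{definition}
The \emph{period domain} is the $G(\Q_p)$-invariant subset
\[
\Omega:=Y^\an\setminus\bigcup_{g\in G(\Q_p)}gZ^\an .
\]
\end{definition}

We choose a $G(\Z_p)$-invariant lattice in $V$ that is the direct sum of its weight components. It defines a norm on $V\otimes\HH(x)$ for every $x\in Y^\an$. With logarithms taken to the base $p$, we set
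\[
\varphi(x,g):=\log\frac{\|g\tilde x\|}{\|\tilde x\|}
\qquad\text{for } x\in Y^\an,\ g\in G(\Q_p).
\]
This function is continuous in $x$, vanishes for $g\in G(\Z_p)$, and satisfies
\begin{equation}\label{eq:cocycle}
\varphi(x,gh)=\varphi(hx,g)+\varphi(x,h).
\end{equation}
We fix a Weyl-invariant Euclidean norm on $X_*(T)\otimes\R$. By the Cartan decomposition, every $g\in G(\Q_p)$ lies in a double coset $G(\Z_p)\nu(p)G(\Z_p)$, and we write $|g|:=|\nu|$.

\begin{lemma}\label{lem:estimate}
The subset $\Omega\subseteq Y^\an$ is open, and consists precisely of the points $x$ for which $\varphi(x,-)$ is bounded below. Moreover, there are $\varepsilon>0$ and a continuous function $\beta\colon\Omega\to\R_{>0}$ such that
\begin{equation}\label{eq:estimate}
\varphi(x,g)\geq\varepsilon|g|+\log\beta(x)
\end{equation}
for all $x\in\Omega$ and $g\in G(\Q_p)$.
\end{lemma}

\begin{proof}
The functions $a_\chi(x):=\|\tilde x_\chi\|/\|\tilde x\|$ are continuous on $Y^\an$, and
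\begin{equation}\label{eq:torus}
\varphi(x,\nu(p))=\max_{\chi}\big(\log a_\chi(x)-\langle\chi,\nu\rangle\big).
\end{equation}
Let $\mathcal{I}$ be the finite collection of the sets $\wt(y)$ with $y\notin Z$. By Lemma~\ref{lem:unstable}(b) there is $\varepsilon>0$ such that $\min_{\chi\in I}\langle\chi,\nu\rangle\leq-\varepsilon|\nu|$ for all $I\in\mathcal{I}$ and all $\nu$. We define
\[
a(x):=\max_{I\in\mathcal{I}}\min_{\chi\in I}a_\chi(x)
\quad\text{and}\quad
\beta(x):=\min_{g\in G(\Z_p)}a(gx).
\]
For $g,g'\in G(\Z_p)$ we have $|a_\chi(gx)-a_\chi(g'x)|\leq\|g-g'\|$. Hence, $(g,x)\mapsto a(gx)$ is continuous on the compact space $G(\Z_p)\times Y^\an$. It follows that the minimum is attained and that $\beta$ is continuous on $Y^\an$. From \eqref{eq:torus} we get $\varphi(x,\nu(p))\geq\varepsilon|\nu|+\log a(x)$. Together with the Cartan decomposition and \eqref{eq:cocycle}, this proves \eqref{eq:estimate} whenever $\beta(x)>0$.

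In particular, $\beta(x)>0$ implies that $\varphi(x,-)$ is bounded below. If $\varphi(x,-)$ is bounded below, then so is $\varphi(gx,-)$ for every $g$, by \eqref{eq:cocycle}. By Lemma~\ref{lem:unstable}(a) and \eqref{eq:torus}, this excludes $gx\in Z^\an$, so that $x\in\Omega$. Finally, $x\in\Omega$ implies $\beta(x)>0$, because $a$ is positive outside of $Z^\an$. Thus, the three conditions are equivalent, and the first one is open.
\end{proof}

\subsection{Compact quotients}\label{sec:quotient}

From now on, $\Gamma\subseteq G(\Q_p)$ is a torsion-free cocompact lattice.

\begin{proposition}\label{prop:quotient}
The quotient $X:=\Gamma\backslash\Omega$ is a smooth proper rigid space over $\Q_p$ of dimension six. The projection $\Omega\to X$ is a local isomorphism and a principal $\Gamma$-bundle.
\end{proposition}

\begin{proof}
Let $A\subseteq\Omega$ be compact, and suppose $x,\gamma x\in A$. By \eqref{eq:cocycle} and \eqref{eq:estimate},
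\[
0=\varphi(\gamma x,\gamma^{-1})+\varphi(x,\gamma)\geq\varepsilon|\gamma|+2\min_A\log\beta .
\]
This confines $\gamma$ to a compact subset of $G(\Q_p)$, and hence to a finite subset of $\Gamma$. Therefore, $\Gamma$ acts properly discontinuously on the locally compact Hausdorff space $\Omega$. The action is free, since $\Gamma$ is torsion-free. Every point thus has an open neighborhood that is disjoint from its non-trivial translates, and these neighborhoods glue to a Hausdorff analytic space $X$ \cite[Sec.~1.3]{Ber93}.

Being locally isomorphic to $Y^\an$, the space $X$ is smooth and without boundary. The preimage of its diagonal in $\Omega\times\Omega$ is the locally finite disjoint union of the graphs of the elements of $\Gamma$; hence, $X$ is separated. For properness it remains to show that $X$ is compact, see \cite[Sec.~3.3]{Ber90}. The set
\[
D:=\{x\in Y^\an\mid\varphi(x,g)\geq-1\text{ for all }g\in G(\Q_p)\}
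\]
is compact and $G(\Z_p)$-invariant, and it lies in $\Omega$ by Lemma~\ref{lem:estimate}. Given $x\in\Omega$, we choose $h$ with $\varphi(x,h)\leq\inf\varphi(x,-)+1$. Then $hx\in D$ by \eqref{eq:cocycle}, and so $\Omega=G(\Q_p)D$. Since $G(\Q_p)$ is a finite union of double cosets $\Gamma g_iG(\Z_p)$, the compact set $\bigcup_ig_iD$ surjects onto $X$.
\end{proof}

\begin{remark}\label{re:small}
For a complete extension $K$ of $\Q_p$ we have $X_K=\Gamma\backslash\Omega_K$. The complement of $\Omega_K$ in $Y_K^\an$ is the union of the three-dimensional subspaces $gZ_K^\an$ with $g\in G(\Q_p)$. In particular, it is small.
\end{remark}

\subsection{Gerbes and twisted sheaves}\label{sec:gerbes}

Since $\Omega_K\times_{X_K}\Omega_K=\Gamma\times\Omega_K$, a 2-cocycle $c\colon\Gamma\times\Gamma\to K^\times$ is a \v Cech cocycle for the \'etale covering $\Omega_K\to X_K$. We obtain a homomorphism
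\[
\h^2(\Gamma,K^\times)\to\h^2_{\text{\'et}}(X_K,\Gm)\colon c\mapsto\alpha_c ,
\]
which is compatible with extensions of $K$.

\begin{definition}
A \emph{$c$-twisted coherent sheaf} is a coherent sheaf $E$ on $\Omega_K$ together with lifts $u_\gamma$ to $E$ of the automorphisms $\gamma\in\Gamma$, such that
\begin{equation}\label{eq:twisted}
u_\gamma u_\delta=c(\gamma,\delta)\,u_{\gamma\delta}.
\end{equation}
It is called a \emph{$c$-twisted vector bundle} if $E$ is locally free. A \emph{$c$-representation} is a non-zero, finite-dimensional $K$-vector space with automorphisms $u_\gamma$ satisfying \eqref{eq:twisted}. The classes $c$ that admit a $c$-representation form the subgroup $R(\Gamma,K)\subseteq\h^2(\Gamma,K^\times)$.
\end{definition}

\begin{remark}\label{re:dictionary}
Locally free sheaves of finite rank on the \'etale site of a rigid space are the same as vector bundles \cite[Sec.~8.2]{FvdP}. The usual dictionary between gerbes, twisted sheaves and Azumaya algebras \cite{Gir,dJ} therefore takes the following form.
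\begin{enumerate}[(a)]
\item We have $\alpha_c\in\Br(X_K)$ if and only if there is a $c$-twisted vector bundle $E$ of everywhere positive rank. In this case, $\sEnd(E)$ descends to an Azumaya algebra of class $\alpha_c$, for the appropriate sign convention in \eqref{eq:brauermap}.
\item We have $\alpha_c=0$ if and only if there is a $c$-twisted line bundle.
\end{enumerate}
The same statements hold for the pullback of $\alpha_c$ along a morphism $X'\to X_K$, with $\Omega_K$ replaced by $\Omega_K\times_{X_K}X'$.
\end{remark}

\section{Restriction to projective subvarieties}\label{sec:restriction}

In this section and the next one, $K$, $Y$, $n$ and $U$ are as in Theorem~\ref{th:C}, and $F:=Y^\an\setminus U$. We embed $Y$ into a projective space by the square of a very ample line bundle. Then every line meets $Y$ in a subscheme of length at most two.

We will use that $K$-points are dense in every strictly $K$-analytic space. On a reduced space, a section of a vector bundle is determined by its values at the $K$-points.

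\subsection{Complete intersections in $U$}

For a point $x$ of a $K$-analytic space, let $d_K(x)$ be the sum of the transcendence degree of the residue field extension and the rational rank of the value group extension of $\HH(x)/K$. This number is additive in towers of complete fields, and it is bounded by the dimension of the space \cite[Sec.~1]{Duc}. In particular, $d_K(x)\leq n-3$ for all $x\in F$. The Gauss point of the affine space $\mathbb{A}^N$ has $d_K=N$, and it lies in every non-empty Zariski open subset.

\begin{lemma}\label{lem:moving}
Let $P$ be a vector space of homogeneous forms of a fixed degree, whose common zero set $W$ in $Y$ satisfies $W^\an\subseteq U$. Let $r\geq n-2$. Then every non-empty Zariski open subset of $P^r$ contains a $K$-point $(f_1,\dots,f_r)$ whose zero scheme $S\subseteq Y$ satisfies $S^\an\subseteq U$.
\end{lemma}

\begin{proof}
We identify $P^r$ with $\mathbb{A}^N$, and consider the incidence scheme $J\subseteq\mathbb{A}^N\times Y$ defined by $f_1(y)=\dots=f_r(y)=0$. Let $J_F\subseteq J^\an$ be the preimage of $F$. This set is closed. Since $Y$ is proper, its image $A\subseteq(\mathbb{A}^N)^\an$ is closed, too.

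A point $x\in F$ does not lie in $W^\an$, so that the fiber of $J^\an$ over $x$ is an affine space over $\HH(x)$ of dimension $N-r$. Every point $\xi$ of this fiber satisfies
\[
d_K(\xi)=d_K(x)+d_{\HH(x)}(\xi)\leq(n-3)+(N-r)<N .
\]
Hence, all points of $A$ have $d_K<N$, and the Gauss point is not in $A$. The complement of $A$ therefore meets the given Zariski open subset in a non-empty open set, and any $K$-point of this set has the required property.
\end{proof}

Let $\WW$ be the set of closed subschemes $W\subseteq Y$ of dimension at most two with $W^\an\subseteq U$. It is directed by inclusion, and it is closed under infinitesimal thickenings. By a \emph{complete intersection surface} we mean a two-dimensional subscheme of $Y$ that is cut out by $n-2$ forms; it may be reducible or non-reduced.

\begin{lemma}\label{lem:cofinal}
Every $W\in\WW$ is contained in a complete intersection surface $S\in\WW$ that is smooth outside of $W$.
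\end{lemma}

\begin{proof}
Let $P$ be the space of forms of a sufficiently large degree that vanish on the scheme $W$. By Bertini's theorem, the zero scheme of a general element of $P^{n-2}$ is smooth of dimension two outside of $W$. Since $\dim W\leq 2$, it is a complete intersection surface. Now we apply Lemma~\ref{lem:moving}.
\end{proof}

Next, we fix a point $w\in U(K)$. Let $\mathrm{Gr}$ be the Grassmannian of linear subspaces of codimension $n-1$ through $w$. Let $\BB\subseteq\mathrm{Gr}^\an$ be the set of subspaces that meet $Y$ transversally, in a curve whose analytification maps into $U$. This set is open, again because $F$ is closed and $Y$ is proper. We obtain a universal curve and an evaluation map,
\[
\pi\colon\CC\to\BB
\quad\text{and}\quad
\ev\colon\CC\to U .
\]
The morphism $\pi$ is smooth and projective. Its geometric fibers are connected, being complete intersections of positive dimension. The point $w$ defines a section of $\pi$, whose image is a divisor $\Delta\subseteq\CC$.

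\begin{lemma}\label{lem:evaluation}
The map $\ev\colon\CC\setminus\Delta\to U\setminus\{w\}$ has \'etale-local sections around every point of $U\setminus\{w\}$.
\end{lemma}

\begin{proof}
Let $x\in U\setminus\{w\}$, let $K'$ be a completed algebraic closure of $\HH(x)$, and let $x'\in Y(K')$ be the corresponding point. The preimage of $F$ in $Y_{K'}^\an$ is small, because the dimension of an analytic space is invariant under extension of the base field. The line through $w$ and $x'$ meets $Y_{K'}$ in just these two reduced points. In other words, the space $P$ of linear forms vanishing at $w$ and $x'$ generates their ideal. By Bertini's theorem, a general element of $P^{n-1}$ cuts $Y_{K'}$ transversally. Lemma~\ref{lem:moving}, applied over $K'$, now shows that the fiber of $\ev$ over $x$ is non-empty.

By construction, $\CC\setminus\Delta$ is open in the analytification of a Zariski locally trivial Grassmann bundle over $Y\setminus\{w\}$. Thus, the fiber over $x$ contains a non-empty open subset of an affine space over $\HH(x)$. The residue field $\kappa(x)$ of $\OO_{U,x}$ is dense in $\HH(x)$, so this open subset contains a point whose coordinates lie in a finite extension of $\kappa(x)$. That extension comes from an \'etale neighborhood of $x$ \cite[Sec.~3.4]{Ber93}. Lifting the coordinates to functions and shrinking the neighborhood gives the section.
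\end{proof}

\subsection{Compatible families of sections}

For a vector bundle $E$ over $U$ we define
\[
M(E):=\varprojlim_{W\in\WW}\h^0(W^\an,E|_{W^\an}).
\]
Since $\WW$ contains all $K$-points $y$ of $U$, an element $s\in M(E)$ has values $s(y)\in E|_y$.

\begin{lemma}\label{lem:values}
An element of $M(E)$ is determined by its values at the $K$-points of $U$.
\end{lemma}

\begin{proof}
Suppose all values of $s$ vanish. A finite subscheme $A\in\WW$ lies in a complete intersection surface $S\in\WW$ that is smooth outside of $A$ (Lemma~\ref{lem:cofinal}). This surface is Cohen--Macaulay and generically reduced, hence reduced. It follows that $s|_S=0$, and so $s|_A=0$. By Krull's intersection theorem, a section over $W^\an$ that vanishes on all finite subschemes of $W$ is zero.
\end{proof}

\begin{proposition}\label{prop:convergence}
The restriction map $\h^0(U,E)\to M(E)$ is bijective.
\end{proposition}

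\begin{proof}
Injectivity is clear. Let $s\in M(E)$. By Lemma~\ref{lem:values}, it suffices to find a section over $U$ with the same values as $s$. We fix $w\in U(K)$, put $E':=\ev^*E$, and proceed in two steps.

(1) There is a section $t$ of $E'$ over $\CC$ with $t(z)=s(\ev(z))$ for all $z\in\CC(K)$. Such a section is unique, so we may construct it near a given point $b\in\BB$. The fiber $\CC_b$ is a smooth connected projective curve over $\HH(b)$. Hence, there is $j\geq 1$ with
\[
\h^0(\CC_b,E'(-j\Delta))=0 .
\]
Over a strictly affinoid neighborhood of $b$, the family $\CC$ and the bundle $E'$ are algebraic, by GAGA \cite{Kop}. By semicontinuity and base change, there is a strictly affinoid neighborhood $\BB'$ of $b$ over which the same vanishing holds for all fibers, and over which $R^1\pi_*E'(-j\Delta)$ is locally free and commutes with base change.

The map $\ev$ sends the thickened divisor $j\Delta$ into the finite subscheme $\mathrm{Spec}(\OO_{Y,w}/\mathfrak{m}_w^j)$, which belongs to $\WW$. Pulling back $s$, we obtain a section $s_j$ of $E'|_{j\Delta}$. The obstruction to extending $s_j$ over $\pi^{-1}(\BB')$ is a section of $R^1\pi_*E'(-j\Delta)$. For $b'\in\BB'(K)$, the curve $\CC_{b'}$ belongs to $\WW$, and $s|_{\CC_{b'}}$ is an extension on that fiber. Thus, the obstruction vanishes at all $K$-points of the reduced space $\BB'$, and so it is zero. Let $t$ be an extension. On each fiber $\CC_{b'}$ the difference between $t$ and $s$ is a section of $E'(-j\Delta)$, and therefore vanishes.

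(2) The section $t$ descends. Pulling it back along the local sections of Lemma~\ref{lem:evaluation} gives sections of $E$ on an \'etale covering of $U\setminus\{w\}$. Their values at $K$-points are those of $s$. Hence, they agree on the fiber products, which are reduced, and descend to a section over $U\setminus\{w\}$ \cite[Sec.~4.1]{Ber93}. Repeating the construction with a second point in place of $w$, and gluing, we obtain the desired section over $U$.
\end{proof}

\section{Algebraization}\label{sec:algebraization}

In this section we prove Theorem~\ref{th:C}. For a closed subscheme $S\subseteq Y$ we denote by $\widehat Y_S$ the formal completion of $Y$ along $S$. We use Grothendieck's Lefschetz theorem in the following form.

\begin{theorem}[{\cite[Exp.~XII]{SGA2}, \cite[Thm.~IV.1.5]{Har}}]\label{th:lefschetz}
Let $S\subseteq Y$ be a complete intersection surface. Then, formal completion is an equivalence from the category of reflexive coherent sheaves on $Y$ that are locally free along $S$ to the category of vector bundles on $\widehat Y_S$.
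\end{theorem}

The references state this for vector bundles on Zariski neighborhoods of $S$. The two formulations agree: since $S$ meets every divisor, the complement of such a neighborhood has codimension at least two, so that vector bundles and their morphisms extend uniquely to reflexive sheaves on $Y$.

\begin{lemma}\label{lem:faithful}
The restriction functor of Theorem~\ref{th:C} is fully faithful. In particular, $\h^0(U,\OO)=K$, and $U$ is connected.
\end{lemma}

\begin{proof}
Let $\E$ and $\E'$ be reflexive sheaves on $Y$ that are locally free over $U$. The sheaf $\mathcal{F}:=\sHom(\E,\E')$ is of the same kind. By Theorem~\ref{th:lefschetz} we have $\h^0(Y,\mathcal{F})=\h^0(\widehat Y_S,\mathcal{F})$ for every complete intersection surface $S\in\WW$. We pass to the limit over $S$. By Lemma~\ref{lem:cofinal} and GAGA, the result is $\h^0(Y,\mathcal{F})=M(\mathcal{F}|_U)$, and by Proposition~\ref{prop:convergence} this is $\h^0(U,\mathcal{F}|_U)$.
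\end{proof}

\begin{lemma}
The restriction functor of Theorem~\ref{th:C} is essentially surjective.
\end{lemma}

\begin{proof}
Let $E$ be a vector bundle over $U$, and let $S\in\WW$ be a complete intersection surface. By GAGA, the restrictions of $E$ to the infinitesimal neighborhoods of $S$ are algebraic, and form a vector bundle $\widehat E_S$ on $\widehat Y_S$. Theorem~\ref{th:lefschetz} provides a reflexive sheaf $\E_S$ on $Y$, locally free along $S$, and an isomorphism $\theta_S$ from its completion to $\widehat E_S$. The pair $(\E_S,\theta_S)$ is unique up to unique isomorphism.

We fix one such surface $S_0$ and put $\E:=\E_{S_0}$. If $S\supseteq S_0$, then $\E_S$, with the restriction of $\theta_S$ to $\widehat Y_{S_0}$, is another algebraization of $\widehat E_{S_0}$. Hence, we may take $\E_S=\E$, with $\theta_S$ extending $\theta_{S_0}$. This extension is unique: two choices differ by an automorphism of $\E$ that is the identity on $\widehat Y_{S_0}$, and hence on $Y$. Consequently, the $\theta_S$ are compatible with all inclusions between surfaces containing $S_0$.

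By Lemma~\ref{lem:cofinal} these surfaces are cofinal in $\WW$. In particular, $\E$ is locally free at every $K$-point of $U$. The locus where $\E$ is not locally free is Zariski closed, and its analytification meets $U$ in a strictly analytic space without $K$-points. Thus, $\E$ is locally free over $U$. Now the $\theta_S$ form an element of $M(\sHom(\E|_U,E))$. By Proposition~\ref{prop:convergence} it comes from a morphism $\E|_U\to E$. This morphism is invertible at all $K$-points, and therefore an isomorphism.
\end{proof}

This completes the proof of Theorem~\ref{th:C}.

\section{Comparison of the two Brauer groups}\label{sec:comparison}

We return to the flag variety $Y$ and the quotient $X=\Gamma\backslash\Omega$. By Remark~\ref{re:small}, Theorem~\ref{th:C} applies to $\Omega_K$ whenever $K$ is algebraically closed. In particular, $\Omega$ and $X$ are geometrically connected (Lemma~\ref{lem:faithful}), and a coherent sheaf on $\Omega_K$ has a well-defined generic rank.

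\subsection{Twisted sheaves and projective representations}

\begin{proof}[Proof of Theorem~\ref{th:B}(a)]
Tensoring a $c$-representation with $\OO_{\Omega_K}$ gives a $c$-twisted vector bundle. By Remark~\ref{re:dictionary}, (iii) implies (i), and (i) implies (ii).

Let $E$ be a $c$-twisted coherent sheaf of positive rank, and assume first that $K$ is algebraically closed. Replacing $E$ by its double dual, we may assume that it is reflexive. Since $\Omega_K$ is smooth, $E$ is then locally free outside of a $\Gamma$-invariant closed analytic subspace $\Sigma$ of codimension at least three. The open set $U:=\Omega_K\setminus\Sigma$ is $\Gamma$-invariant and has small complement in $Y_K^\an$. By Theorem~\ref{th:C} we have $E|_U\cong\E|_U$ for a non-zero reflexive sheaf $\E$ on $Y_K$, and
\[
\h^0(U,E(m))\cong\h^0(Y_K,\E(m))
\]
for all $m\in\Z$. The right-hand side is finite-dimensional, and it is non-zero for large $m$. Since $\OO(1)$ is $G$-equivariant, the lifts $u_\gamma$ act on the left-hand side and satisfy \eqref{eq:twisted}. This is a $c$-representation.

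For general $K$ we obtain a $c$-representation over a completed algebraic closure of $K$. Being a cocompact lattice, $\Gamma$ is finitely generated. Hence, the $c$-representations of a given dimension form an affine scheme of finite type over $K$. This scheme is non-empty, so it has a point over a finite extension of $K$. Restriction of scalars gives a $c$-representation over $K$.
\end{proof}

\subsection{Azumaya algebras}

\begin{proof}[Proof of Theorem~\ref{th:B}(b)]
Suppose $\alpha_c=0$, so that there is a $c$-twisted line bundle. By Theorem~\ref{th:C}, the line bundle and the lifts $u_\gamma$ extend to a reflexive sheaf of rank one on $Y_K$, which is a line bundle because $Y_K$ is smooth. Since $G$ is simply connected, this line bundle has a $G$-equivariant structure. The resulting lifts of the elements $\gamma$ differ from the $u_\gamma$ by scalars in $K^\times$. Thus, $c$ is a coboundary, and $c\mapsto\alpha_c$ is injective.

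Now let $\mathcal{A}$ be an Azumaya algebra over $X_K$. By Theorem~\ref{th:C}, its pullback to $\Omega_K$ extends to a reflexive sheaf $\mathcal{A}'$ on $Y_K$. The unit, the multiplication and the $\Gamma$-equivariant structure extend by full faithfulness. The locus where $\mathcal{A}'$ is not an Azumaya algebra is Zariski closed, $\Gamma$-invariant, and different from $Y_K$. Since $\Gamma$ is Zariski dense in $G$ \cite[Sec.~II.4]{Mar} and $G$ acts transitively on $Y$, this locus is empty.

The variety $Y_K$ is smooth, projective and rational, so that $\Br(Y_K)=0$. Hence, $\mathcal{A}'\cong\sEnd(\E)$ for a vector bundle $\E$ of some rank $r>0$. The action of $\gamma\in\Gamma$ on $\mathcal{A}'$ is induced by an isomorphism $\gamma^*\E\cong\E\otimes L_\gamma$, where $L_\gamma$ is a line bundle. The connected group $G$ acts trivially on $\mathrm{Pic}(Y_K)\cong\Z^2$. Taking determinants, we see that $L_\gamma^{\otimes r}$, and hence $L_\gamma$, is trivial.

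The action of $\gamma$ is therefore induced by a lift $u_\gamma$ to $\E$, which is unique up to $K^\times$. These lifts satisfy \eqref{eq:twisted} for some cocycle $c$. Thus, $\E|_{\Omega_K}$ is a $c$-twisted vector bundle whose endomorphism algebra descends to $\mathcal{A}$. It follows that $\mathcal{A}$ has class $\alpha_c$, and $c\in R(\Gamma,K)$ by part (a). Conversely, part (a) shows that $R(\Gamma,K)$ maps into $\Br(X_K)$.
\end{proof}

\subsection{The counterexamples}

In Appendix~\ref{sec:lattices} we prove the following statement.

\begin{proposition}\label{prop:lattices}
For every prime $p$ there are torsion-free cocompact lattices $\Gamma\subseteq G(\Q_p)$, with arbitrarily large second Betti number $b$, that have the following properties.
\begin{enumerate}[(a)]
\item If $K$ is algebraically closed of characteristic zero, then $\h^2(\Gamma,K^\times)\cong(K^\times)^b$, and $R(\Gamma,K)$ is finite.
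\item There is a class $c\in\h^2(\Gamma,\{\pm1\})$ that has no $c$-representation over any field of characteristic zero.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:A}]
Let $\Gamma$ and $c$ be as in Proposition~\ref{prop:lattices}, and put $X:=\Gamma\backslash\Omega$. We have seen that $X$ is smooth, proper and geometrically connected of dimension six. The class $\alpha:=\alpha_c$ is defined over $\Q_p$ and is killed by two. By Theorem~\ref{th:B}(a) we have $\alpha_K\notin\Br(X_K)$ for every complete extension $K$; in particular, $\alpha\neq0$. If $K$ is algebraically closed, then Theorem~\ref{th:B}(b) shows that $\Br(X_K)\cong R(\Gamma,K)$ is finite, and that the torsion subgroup $(\Q/\Z)^b$ of $\h^2(\Gamma,K^\times)$ embeds into $\Br'(X_K)$.
\end{proof}

\begin{corollary}\label{co:covers}
Let $X$ and $\alpha$ be as above, and let $K$ be a complete extension of $\Q_p$.
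\begin{enumerate}[(a)]
\item For every $d\geq6$ there is a smooth proper rigid space of dimension $d$ over $K$ with $\Br\neq\Br'$.
\item Let $f\colon X'\to X_K$ be a proper morphism that is finite and surjective over a non-empty open subset of $X_K$. Then $f^*\alpha_K\notin\Br(X')$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), we pull back $\alpha_K$ to $X_K\times\PP^{d-6}$. An Azumaya algebra representing the pullback would restrict to one on $X_K\times\{\mathrm{pt}\}$ representing $\alpha_K$.

For (b), suppose $f^*\alpha_K\in\Br(X')$. Then there is a $c$-twisted vector bundle of everywhere positive rank on $\Omega_K\times_{X_K}X'$. Its direct image on $\Omega_K$ is coherent \cite{Kie} and $c$-twisted. Its support contains a non-empty open set, so it has positive rank. This contradicts Theorem~\ref{th:B}(a).
\end{proof}

\begin{remark}
The space $X$ is not algebraic. Indeed, an algebraic variety is birationally dominated by a projective one, and there Gabber's theorem would contradict Corollary~\ref{co:covers}(b). Our results therefore do not decide Grothendieck's question for separated schemes. We also make no claim about rigid spaces of dimension less than six, or over fields of equal characteristic.
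\end{remark}

\appendix

\section{Multipliers of arithmetic lattices}\label{sec:lattices}

In this appendix we prove Proposition~\ref{prop:lattices}. Cohomology of profinite groups is continuous cohomology, and $\widehat\Gamma$ denotes the profinite completion of a group $\Gamma$.

\subsection{The lattices}

Let $\mathbf{G}\subseteq\mathrm{GL}_7$ be the automorphism group of the Cayley octonion division algebra over $\Q$. It is simply connected of type $G_2$, the group $\mathbf{G}(\R)$ is compact, and $\mathbf{G}$ is isomorphic to $G$ over $\Q_q$ for every prime $q$. We put $\Lambda:=\mathbf{G}(\Z[1/p])$, and use the following known results.

\begin{theorem}\label{th:csp}
The group $\Lambda$ is a cocompact lattice in $G(\Q_p)$, and the natural map
\[
\widehat\Lambda\to\prod_{q\neq p}\mathbf{G}(\Z_q)
\]
is an isomorphism.
\end{theorem}

The first statement is reduction theory \cite[Ch.~5]{PlR}, and surjectivity is strong approximation \cite[Sec.~7.4]{PlR}. Injectivity is the congruence subgroup property for the set of places $S=\{\infty,p\}$, which is obtained as follows. For groups of type $G_2$ with $S$-rank at least two, the congruence kernel is central; this is due to Rapinchuk, see \cite{Rap} and \cite[Sec.~9.5]{PlR}. Since the Margulis--Platonov conjecture is known in type $G_2$, the kernel is then dual to the metaplectic kernel. The latter is trivial by a theorem of Prasad and Rapinchuk, because $\mathbf{G}$ is isotropic at the finite place $p\in S$. For the last two steps, see \cite[Sec.~3.5 and Thms.~2, 3]{PrR}.

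We fix an odd prime $q_0\neq p$. For $n\geq1$, let $\Gamma_n\subseteq\Lambda$ be the principal congruence subgroup of level $q_0^n$. It is torsion-free by Minkowski's lemma, and Theorem~\ref{th:csp} gives
\begin{equation}\label{eq:completion}
\widehat\Gamma_n=\prod_{q\neq p}P_q ,
\end{equation}
where $P_q=\mathbf{G}(\Z_q)$ for $q\neq q_0$, and $P_{q_0}$ is an open pro-$q_0$ subgroup of $\mathbf{G}(\Z_{q_0})$.

\begin{lemma}\label{lem:betti}
The group $\h_2(\Gamma_n,\Z)$ is free of finite rank $b_n$, and $b_n\to\infty$.
\end{lemma}

\begin{proof}
The Bruhat--Tits building of $G(\Q_p)$ is a contractible simplicial complex of dimension two. The group $\Gamma_n$ acts freely on its simplices, with finitely many orbits. The quotient is thus a finite two-dimensional classifying space, and $\h_2(\Gamma_n,\Z)$ is free of finite rank.

Let $v$, $e$ and $f$ be the numbers of vertices, edges and triangles of the quotient. Every edge of the building lies in $p+1\geq3$ triangles, so that $3f=(p+1)e$ and $e\leq f$. We obtain $1+b_n\geq v-e+f\geq v$. Finally, $v$ is proportional to the index $[\Gamma_1:\Gamma_n]$, which tends to infinity.
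\end{proof}

\subsection{Cohomology of the profinite completion}

\begin{lemma}\label{lem:profinite}
The group $\h^2(\widehat\Gamma_n,\Q/\Z)$ is finite, and the order of its 2-primary part is independent of $n$.
\end{lemma}

\begin{proof}
Let $\mathcal{S}$ be a finite set of primes that contains $2$, $3$ and $q_0$, such that $\mathbf{G}(\Z_q)\cong G(\Z_q)$ for $q\notin\mathcal{S}$. We put $P_p:=1$. For a prime $\ell$, we call a profinite group \emph{$\ell$-negligible} if its first and second cohomology with coefficients in $\F_\ell$ vanish. By the K\"unneth formula, products of $\ell$-negligible groups are $\ell$-negligible. By the Hochschild--Serre spectral sequence, dividing by an $\ell$-negligible closed normal subgroup does not change $\h^2(-,\Q_\ell/\Z_\ell)$.

For $q\notin\mathcal{S}\cup\{\ell,p\}$ the group $P_q$ is $\ell$-negligible. Indeed, the kernel of $G(\Z_q)\to G(\F_q)$ is pro-$q$, and $G(\F_q)$ is perfect with trivial Schur multiplier for $q\geq5$ \cite{Ste}.

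(1) Each primary part is finite. Every $P_q$ has an open normal pro-$q$ subgroup. Together with \eqref{eq:completion}, this gives
\[
\h^2(\widehat\Gamma_n,\Q_\ell/\Z_\ell)\cong\h^2(P,\Q_\ell/\Z_\ell),
\]
where $P$ is the product of $P_\ell$ and a finite group. For $\ell=2$ the whole factor $P_{q_0}$ is negligible, so that $P$ can be chosen independently of $n$. Now, $P$ is a compact $\ell$-adic Lie group whose Lie algebra is semisimple or zero. By Lazard's theorems \cite[Ch.~V]{Laz}, the groups $\h^i(P,\Z_\ell)$ are finitely generated over $\Z_\ell$, and $\h^2(P,\Q_\ell)$ embeds into the second cohomology of the Lie algebra. The latter vanishes by Whitehead's lemma. Hence, $\h^2(P,\Q_\ell/\Z_\ell)$ is the torsion subgroup of $\h^3(P,\Z_\ell)$, which is finite.

(2) Almost all primary parts vanish. Suppose that $\ell\geq17$, that $\ell\notin\mathcal{S}\cup\{p\}$, and that $\ell$ does not divide the supernatural order of $P_q$ for any $q\in\mathcal{S}$. This excludes finitely many primes. All factors $P_q$ with $q\neq\ell$ are then $\ell$-negligible, and we claim that $P_\ell=G(\Z_\ell)$ is so, too.

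Let $\mathfrak{g}$ be the Lie algebra of $G$ over $\F_\ell$. The kernel of $G(\Z_\ell)\to G(\F_\ell)$ is a uniform pro-$\ell$ group, and its cohomology with coefficients in $\F_\ell$ is the exterior algebra $\bigwedge\mathfrak{g}^*$ \cite[Ch.~V]{Laz}. It therefore suffices to show that
\[
\textstyle\h^i\big(G(\F_\ell),\bigwedge^j\mathfrak{g}^*\big)=0\qquad\text{for } i+j\in\{1,2\}.
\]
For $j=0$ this was noted above. For $i=0$ it holds because $\mathfrak{g}$ is non-trivial and absolutely irreducible, so that every invariant bilinear form is a multiple of the Killing form, which is symmetric and non-degenerate. For $i=j=1$ we use Guralnick's theorem \cite{Gur}: in characteristic $\ell$, a faithful module of dimension at most $\ell-2$ over a finite group without non-trivial normal $\ell$-subgroups is semisimple. It applies to all extensions of $\F_\ell$ by $\mathfrak{g}^*$, as these have dimension $15$.

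Thus, $\h^2(\widehat\Gamma_n,\F_\ell)=0$. This group surjects onto the $\ell$-torsion of $\h^2(\widehat\Gamma_n,\Q/\Z)$, so the $\ell$-primary part vanishes.
\end{proof}

\begin{lemma}\label{lem:malcev}
Let $\Gamma$ be a finitely generated group, let $K$ be an algebraically closed field of characteristic zero, and let $\mu\subseteq K^\times$ be the group of roots of unity. Then $R(\Gamma,K)$ is contained in the image of $\h^2(\widehat\Gamma,\mu)\to\h^2(\Gamma,K^\times)$.
\end{lemma}

\begin{proof}
Given a $c$-representation of dimension $r$, we rescale the operators $u_\gamma$ so that they have determinant one. This changes $c$ by a coboundary, and afterwards $c$ takes values in $\mu_r$. The subgroup of $\mathrm{SL}_r(K)$ generated by $\mu_r$ and the $u_\gamma$ is finitely generated, and hence residually finite by Malcev's theorem. It therefore has a finite quotient $Q$ into which $\mu_r$ injects. The central extension of $\Gamma$ defined by $c$ is the pullback of the central extension $Q\to Q/\mu_r$ along the homomorphism $\gamma\mapsto[u_\gamma]$.
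\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lattices}]
Let $\Gamma=\Gamma_n$ and $b=b_n$. For a divisible abelian group $A$ we have $\h^2(\Gamma,A)=\Hom(\h_2(\Gamma,\Z),A)\cong A^b$. Let $I_n\subseteq\h^2(\Gamma,\Q/\Z)$ be the image of $\h^2(\widehat\Gamma,\Q/\Z)$. If $K$ is algebraically closed of characteristic zero, then any isomorphism $\Q/\Z\cong\mu$ embeds $\h^2(\Gamma,\Q/\Z)$ into $\h^2(\Gamma,K^\times)\cong(K^\times)^b$, and $R(\Gamma,K)\subseteq I_n$ by Lemma~\ref{lem:malcev}. Since $I_n$ is finite by Lemma~\ref{lem:profinite}, we have (a).

By the universal coefficient theorem, the image of $\h^2(\Gamma,\{\pm1\})$ in $\h^2(\Gamma,\Q/\Z)$ has order $2^{b_n}$. By Lemmas~\ref{lem:betti} and~\ref{lem:profinite}, this exceeds the order of the 2-primary part of $I_n$ for all large $n$. For such $n$ we choose $c\in\h^2(\Gamma,\{\pm1\})$ with image outside of $I_n$. There is no $c$-representation over an algebraically closed field of characteristic zero, and hence none over any of its subfields. This proves (b).
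\end{proof}

\section*{Table of Notation}
\addcontentsline{toc}{section}{Table of Notation}

\begin{tabular}{ll}
$G$, $\mathbf{G}$ & the split group of type $G_2$, and its definite form over $\Q$\\
$Y$ & the flag variety of $G$; in Sections~\ref{sec:restriction} and~\ref{sec:algebraization}, any variety as in Theorem~\ref{th:C}\\
$\Omega$, $X$ & the period domain and its quotient $\Gamma\backslash\Omega$, Section~\ref{sec:domain}\\
$\alpha_c$ & the gerbe class defined by a group cocycle $c$, Section~\ref{sec:gerbes}\\
$R(\Gamma,K)$ & the multipliers of finite-dimensional projective representations\\
$\HH(x)$, $d_K(x)$ & the completed residue field of a point, and its dimension over $K$\\
$\WW$ & the projective subschemes of $U$ of dimension at most two\\
$M(E)$ & the compatible families of sections of $E$ over the members of $\WW$
\end{tabular}

\end{document}
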